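\documentclass[10pt]{article}

\usepackage{a4wide}
\usepackage{amsmath,amssymb}

\title{\textbf{On Weak Turbulence of Yang-Mills Fields\\ on the Einstein Cylinder}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}
\newenvironment{proof*}{\smallskip\par\noindent\emph{Proof. }
 \ignorespaces}{\hfill$\Box$\smallskip\par\ignorespaces}

\newcommand{\bA}{\mathbf{A}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dd}{\mathsf{d}}

\begin{document}
\maketitle

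\begin{abstract}
We study small solutions of the Yang-Mills equations on
$\mathbb{R}\times S^3$ for a compact gauge group with non-abelian Lie
algebra. We construct smooth solutions of arbitrarily small amplitude which
move all but an arbitrarily small fraction of their energy to frequencies
that are higher by any prescribed factor. We deduce that for every $s>1$ the
gauge invariant Sobolev norm of order $s$ can grow from an arbitrarily small
to an arbitrarily large value. This range of $s$ is optimal.
\end{abstract}

\section{Introduction}

A theorem of Colliander, Keel, Staffilani, Takaoka and Tao
(\cite{Colliander+}) says that the defocusing cubic Schr\"odinger equation on
the two-torus has, for any $s>1$, solutions which start arbitrarily small in
$H^s$ and later become arbitrarily large. Physically this means that a wave
which cannot disperse may use a very weak self-interaction to push energy to
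very small scales. The phenomenon is known as weak turbulence, and it is a
long-standing problem to find out which Hamiltonian field equations display
it (see \cite{Bourgain}). It has since been quantified (\cite{Guardia+}) and
related results have been found for a half-wave equation (\cite{Gerard+}) and
recently for quasilinear Schr\"odinger equations (\cite{Cacchio+}) and for
nonlinear waves on Schwarzschild-anti-de Sitter spacetimes (\cite{Kehle+}).

Here we settle this question for the Yang-Mills equations on the Einstein
cylinder $\mathbb{R}\times S^3$. Smooth solutions exist for all times
(\cite{Choquet+,Chrusciel+}) and all linearised frequencies are integers. Like
the conformal cubic wave equation (\cite{Bizon+2}), the system has therefore
been used as a model for the turbulent instability of anti-de Sitter spacetime
proposed in \cite{Bizon+1}. The closest earlier work assumes spherical
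symmetry. In that class the energy transfer has been studied numerically and
through the resonant approximation (\cite{Maliborski,Terzi}), with
\cite{Maliborski} reporting recurrent behaviour of the higher Sobolev norms
near the vacuum, and small time-periodic solutions are known to exist
(\cite{Chatzikaleas+}). Cascades to high frequencies are also seen in lattice
simulations in flat space (e.g. \cite{Kurkela+}). We know of no previous proof
that a Sobolev norm of a small Yang-Mills field on $S^3$ can grow even by an
arbitrarily large factor. We will show that almost all of the energy can be
moved up in frequency by any given factor (theorem \ref{cascade}) and that the
full analogue of the theorem of \cite{Colliander+} holds (theorem
\ref{instability}).

Our solutions are thin beams of light which run around a great circle and
carry a colour charge density. All parts of a beam have the same speed, so the
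Coulomb force between them changes their frequencies but hardly their relative
positions, and its effect accumulates. Several ingredients have antecedents.
Effective Hamiltonians which are quadratic in the charge density, like the one
we obtain, have been derived in the physics literature on spin matrix theory
(\cite{Harmark+,Baiguera+}). Energy exchange between beams drives the
instability proof of \cite{Moschidis} for the Einstein-Vlasov system, and
shaping a bunch of charge so that a small part of it gains much energy is an
idea from wake field acceleration (\cite{Bane+}).

Section \ref{YMsection} fixes the norms and reduces the dynamics of small
fields to a cubic resonant system. In section \ref{beamsection} we compute
this system on beams and in section \ref{highsection} we solve it in the limit
of high frequency. The main results are proved in section \ref{mainsection},
where a conformal deformation of the cylinder turns growth by a large factor
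into growth from small to large values. Section \ref{conclusions} discusses
what remains open.

\section{Yang-Mills fields on the Einstein cylinder}\label{YMsection}

The Einstein cylinder has the metric $g=-dt^2+h$, where $h$ is the metric of
the unit sphere. Let $\g$ be the Lie algebra of a compact Lie group, with an
invariant inner product. We split a $\g$-valued one-form as $\bA=A_0dt+A$ and
write $D$ for the covariant exterior derivative of $A$ on $S^3$,
$F_A=dA+\frac12[A\wedge A]$, $B=*F_A$ and $E=\partial_tA-DA_0$. The pair
$(E,B)$ will be denoted by $F$.
\begin{definition}
A \emph{Yang-Mills field} on a time interval is a smooth $\bA$ such that
\[
D^*E=0,\qquad J:=\partial_tE+[A_0,E]+D^*F_A=0.
\]
Let $\Delta_A=\nabla_A^*\nabla_A$ be the connection Laplacian on $\g$-valued
one-forms on $S^3$ and $\Lambda_A:=(2+\Delta_A)^{1/2}$. The \emph{Sobolev norm
of order $s$} and, if $F\neq0$, the \emph{energy spectrum} at time $t$ are
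\[
\|\bA(t)\|_s:=\|\Lambda_{A(t)}^{s-1}F(t)\|_{L^2},\qquad
\mu_t(I):=\frac{\|1_I(\Lambda_{A(t)})F(t)\|_{L^2}^2}{\|F(t)\|_{L^2}^2},
\quad I\subset\mathbb{R}.
\]
\end{definition}
Both notions are gauge invariant and $\frac12\|\bA(t)\|_1^2$ is the conserved
energy. On coclosed forms we have $\Lambda_0=|\curl|$, so $\mu_t(I)$ is the
fraction of the energy at frequencies in $I$. For the ordinary Sobolev norms
of $F$ we take $\|F\|_{H^r}:=\|\Lambda_0^rF\|_{L^2}$.

If $\g$ is not abelian it contains a copy of $\mathfrak{su}(2)$, on which the
inner product is a multiple of the standard one. All our fields will take
values there, so until section \ref{mainsection} we let
$\g=\mathfrak{su}(2)$, with an orthonormal basis such that $[e_1,e_2]=e_3$ and
cyclically. Complex conjugation is taken with respect to $\g$. The elements
$e_{\pm}:=(e_1\mp ie_2)/\sqrt2$ satisfy
\begin{equation}\label{su2}
\bar e_+=e_-,\qquad [e_3,e_{\pm}]=\pm ie_{\pm},\qquad [e_+,e_-]=ie_3.
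\end{equation}

We construct solutions in the Coulomb gauge. For $k\ge3$ let $\mathcal{X}^k$
be the space of pairs $x=(A,P)\in H^k\times H^{k-1}$ of coclosed $\g$-valued
one-forms and let $\Pi$ be the $L^2$-projection onto coclosed forms. The
\emph{charge} $Q(x)\in\g$ is the mean value of $D^*P=-[A^i,P_i]$. Because
$d^*A=0$ we have $L_A:=d^*D=D^*d$ on functions, and for small $A$ this is an
isomorphism between the functions of mean zero in $H^{k+1}$ and in $H^{k-1}$.
For small $x$ we put
\[
E:=P+dL_A^{-1}(Q-D^*P),\qquad A_0:=-L_A^{-1}d^*E,
\]
so that $E-P$ and $A_0$ are $O(\|x\|^2)$, and we consider the system
\begin{equation}\label{Coulomb}
\partial_tA=P+\Pi[A,A_0],\qquad \partial_tP=-\Pi(D^*F_A+[A_0,E]).
\end{equation}
It has the form $\partial_tx=\mathcal{L}x+\mathcal{N}(x)$, where
$\mathcal{L}(A,P)=(P,-\curl^2A)$ and
\[
\mathcal{N}(x)=\mathcal{N}_2(x,x)+\mathcal{N}_3(x)+O(\|x\|^4)
\]
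is a smooth map from a neighbourhood of $0$ in $\mathcal{X}^k$ into
$\mathcal{X}^k$, with $\mathcal{N}_2$ symmetric bilinear and $\mathcal{N}_3$
cubic. The system is therefore semilinear. Its flow over a fixed time is a
smooth map near $0$, and by elliptic regularity and the usual product
estimates smooth data remain smooth while they are small in $\mathcal{X}^3$.
Everything commutes with $SO(4)$ and with constant gauge transformations.
\begin{lemma}\label{constraint}
Along a small smooth solution of (\ref{Coulomb}) the charge is constant, $E$
is the electric field of $\bA=A_0dt+A$, $D^*E=Q$ and $J=dL_A^{-1}[A_0,Q]$. In
particular $\bA$ is a Yang-Mills field if $Q=0$.
\end{lemma}
\begin{proof*}
By construction $D^*E=Q$ and $E+DA_0$ is coclosed, so
$E+DA_0=P+\Pi[A,A_0]=\partial_tA$. The second equation says that $\Pi J=0$, so
$J=d\chi$ with $\chi$ of mean zero. The identities $D^*D^*F_A=0$ and
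$[E^i,E_i]=0$ give $L_A\chi=D^*J=\partial_tQ+[A_0,Q]$. Taking mean values
shows that $\partial_tQ=0$ and the formula for $J$ follows.
\end{proof*}

We recall the spectrum of $\curl$ on the complex coclosed one-forms on $S^3$
(see e.g. \cite{Ikeda+}). Its eigenvalues are $\pm\omega$ with
$\omega=2,3,\ldots$, and the two eigenspaces of frequency $\omega$ are the
irreducible representations of $SU(2)\times SU(2)$ with spins
\begin{equation}\label{spins}
(j,j')=\left(\tfrac{\omega}{2},\tfrac{\omega}{2}-1\right)\quad\mbox{and}\quad
\left(\tfrac{\omega}{2}-1,\tfrac{\omega}{2}\right).
\end{equation}
Hence $e^{2\pi\mathcal{L}}=I$. For a smooth $2\pi$-periodic function $y$ of
$t$ we define
\[
\langle y\rangle(t):=\frac{1}{2\pi}\int_0^{2\pi}e^{-r\mathcal{L}}y(t+r)\,dr,
\qquad
\mathcal{G}y(t):=\frac{1}{2\pi}\int_0^{2\pi}r\,e^{-r\mathcal{L}}y(t+r)\,dr.
\]
Then $\langle y\rangle$ solves the linear equation and
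$(\partial_t-\mathcal{L})\mathcal{G}y=y-\langle y\rangle$. The next lemma says
that there are no quadratic resonances (cf. \cite{Chatzikaleas+} for the
spherically symmetric case).
\begin{lemma}\label{return}
The flow of (\ref{Coulomb}) over the time $2\pi$ has the form
$\Phi(x)=x+2\pi\mathcal{R}(x)+O(\|x\|^4)$ in each $\mathcal{X}^k$, where
$\mathcal{R}$ is a bounded homogeneous cubic map. For smooth $x$ put
\[
x_1:=e^{t\mathcal{L}}x,\quad x_2:=\mathcal{G}\mathcal{N}_2(x_1,x_1),\quad
y:=\mathcal{N}_3(x_1)+2\mathcal{N}_2(x_1,x_2),\quad
x_3:=\mathcal{G}y,\quad x_*:=\langle y\rangle.
\]
Then $\mathcal{R}(x)=x_*(0)$, and on $[0,2\pi]$ there are solutions of
(\ref{Coulomb}) with the expansion
\begin{equation}\label{expansion}
\eps x_1+\eps^2x_2+\eps^3(x_3+tx_*)+O(\eps^4).
\end{equation}
\end{lemma}
\begin{proof*}
When expanded in eigenspaces, $\langle\mathcal{N}_2(x_1,x_1)\rangle$ only
involves $SO(4)$-invariant trilinear forms on three of the spaces
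(\ref{spins}) for which, after relabelling, $\omega_3=\omega_1+\omega_2$. A
non-zero form requires $j_3\le j_1+j_2$ and $j'_3\le j'_1+j'_2$. Adding these
gives $\omega_3-1\le\omega_1+\omega_2-2$, which is false. So
$\langle\mathcal{N}_2(x_1,x_1)\rangle=0$, and by Duhamel's formula $\Phi$ has
no quadratic term. It also follows that the polynomial in (\ref{expansion})
solves (\ref{Coulomb}) up to $O(\eps^4)$, so it differs by $O(\eps^4)$ from
the solution with the same initial value. Its increment over one period is
$2\pi\eps^3x_*(0)$, which identifies $\mathcal{R}(x)$.
\end{proof*}

\begin{corollary}\label{averaging}
Let $y(\tau)$, $0\le\tau\le\tau_0$, be a smooth solution of
$\partial_{\tau}y=\mathcal{R}(y)$ with $Q(y(0))=0$ and let $t_{\eps}$ be the
largest multiple of $2\pi$ not exceeding $\tau_0\eps^{-2}$. For small $\eps>0$
the solution $x(t)$ of (\ref{Coulomb}) with $x(0)=\eps y(0)$ defines a
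Yang-Mills field on $[0,t_{\eps}]$. In each $\mathcal{X}^k$ it is uniformly
$O(\eps)$ and $\eps^{-1}x(t_{\eps})\to y(\tau_0)$.
\end{corollary}
\begin{proof*}
Both $\eps^{-1}x(2\pi n)$ and $y(2\pi n\eps^2)$ satisfy
$y_{n+1}=y_n+2\pi\eps^2\mathcal{R}(y_n)+O(\eps^3)$, the former as long as it
stays within distance $1$ of the latter. Their distance $\delta_n$ thus obeys
$\delta_{n+1}\le(1+C\eps^2)\delta_n+C\eps^3$ with $\delta_0=0$, and by
induction $\delta_n=O(\eps)$ for $2\pi n\le t_{\eps}$. Lemma \ref{constraint}
completes the proof.
\end{proof*}

\section{The resonant system of a beam}\label{beamsection}

We now compute $\mathcal{R}$ on a special family of data. Regard $S^3$ as the
set of unit vectors $\zeta\in\mathbb{C}^2$ and use $t$ and $z:=e^{-it}\zeta$
as coordinates on the cylinder. The one-forms
$\vartheta:=\im(\bar z_1dz_1+\bar z_2dz_2)$ and $\beta:=z_1dz_2-z_2dz_1$
satisfy
\begin{equation}\label{frame}
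g=2\vartheta\,dt+\vartheta^2+|\beta|^2,\qquad
d\vartheta=i\beta\wedge\bar\beta,\qquad d\beta=2i\vartheta\wedge\beta.
\end{equation}
Let $(K,\xi,Z,\bar Z)$ be the frame dual to $(dt,\vartheta,\beta,\bar\beta)$.
These vector fields are divergence free, $K$ commutes with the others and
\[
[Z,\bar Z]=-i\xi,\qquad [\xi,Z]=-2iZ.
\]
In the original coordinates $\xi$ generates $\zeta\mapsto e^{ir}\zeta$,
$K=\partial_t+\xi$, and $\beta$ has no $dt$-component.

Functions of $z\in S^3$ decompose orthogonally into the spaces
$\mathcal{H}_{m,n}$ of harmonic polynomials of degree $m$ in $z$ and $n$ in
$\bar z$. The operator $Z=\bar z_1\partial_{z_2}-\bar z_2\partial_{z_1}$
annihilates $\mathcal{H}_{0,n}$ and maps $\mathcal{H}_{m,n}$ injectively to
$\mathcal{H}_{m-1,n+1}$ when $m\ge1$ (see \cite{Folland}). We call a function
of $z$ \emph{holomorphic} if it only has components in the spaces
$\mathcal{H}_{m,0}$ and we write $\Pi_{\mathrm{h}}$ for the projection onto
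such functions. Note that $\Pi_{\mathrm{h}}Z=0$. As the mean value of
$|z_1|^{2m}$ is $1/(m+1)$, we also have
\begin{equation}\label{Szego}
\Pi_{\mathrm{h}}(z_1^m\bar z_1^n)=\frac{m-n+1}{m+1}\,z_1^{m-n}\quad(m\ge n),
\qquad \Pi_{\mathrm{h}}(z_1^m\bar z_1^n)=0\quad(m<n).
\end{equation}

\begin{lemma}\label{invariant}
The smooth solutions of $\partial_tx=\mathcal{L}x$ which are invariant under
the flow of $K$ are exactly those with $A=u\beta+\bar u\bar\beta$ for a smooth
holomorphic $\g_{\mathbb{C}}$-valued function $u(z)$. The part of $u$ of
degree $n$ has frequency $n+2$.
\end{lemma}
\begin{proof*}
For $u\in\mathcal{H}_{n,0}$ we have $d(u\beta)=i(n+2)u\,\vartheta\wedge\beta$,
so on each time slice $u\beta$ is an eigenform of $\curl$ of frequency
$\omega=n+2$. Its time dependence is $e^{-i\omega t}$. This gives $\omega-1$
independent invariant solutions. Conversely, $e^{-i\omega t}\alpha$ is
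invariant iff the Lie derivative of $\alpha$ along $\xi$ is $i\omega\alpha$,
i.e. iff $\alpha$ has weight $\omega/2$ for the $SU(2)$ factor to which $\xi$
belongs. By (\ref{spins}) this weight space has dimension $\omega-1$.
\end{proof*}

\begin{definition}
A \emph{beam} is a pair $c=(c^+,c^-)$ of rapidly decreasing complex sequences
$(c_n^{\pm})_{n\ge0}$. We let $x(c)$ be the initial value of the linear
solution with
\[
u=\sum_{n\ge0}\sqrt{\frac{n+1}{n+2}}\;(c_n^+e_++c_n^-e_-)\,z_1^n.
\]
The beam is \emph{neutral} if $\sum|c_n^+|^2=\sum|c_n^-|^2$.
\end{definition}
Write $|c_n|^2:=|c_n^+|^2+|c_n^-|^2$. Up to a constant factor the energy of
this linear solution at frequency $n+2$ is $(n+2)|c_n|^2$, and
$Q(x(c))=4\sum(|c_n^+|^2-|c_n^-|^2)e_3$.

We identify a sequence with the function $\sum c_ne^{in\theta}$ on the circle,
and from now on $\|\cdot\|$ is the norm of $L^2(d\theta/2\pi)$. Let
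\[
d_n:=\sqrt{(n+1)(n+2)},\qquad
\kappa(m,n):=\frac{\min(d_m,d_n)}{\max(d_m,d_n)},\qquad m,n\ge0,
\]
and $\kappa(m,n):=0$ if an index is negative. For a real function $U$ of mean
zero on the circle and for a beam $c$ we define the symmetric operator $T_U$
and the real functions $q(c)$ and $V(c)$ by
\begin{gather*}
(T_Ub)_m:=\sum_nU_{m-n}\,\kappa(m,n)\,b_n,\\
q_l:=\sum_n\kappa(n+l,n)\left(c^+_{n+l}\overline{c^+_n}
-c^-_{n+l}\overline{c^-_n}\right),\qquad V_l:=\frac{2q_l}{|l|}\ \ (l\neq0),
\qquad V_0:=0.
\end{gather*}
One may think of $q$ as a charge density and of $V$ as its potential. They are
related to $T_U$ by
\begin{equation}\label{duality}
\int U\,q(c)\,\frac{d\theta}{2\pi}
=\langle c^+,T_Uc^+\rangle-\langle c^-,T_Uc^-\rangle.
\end{equation}
Our reduced system is
\begin{equation}\label{beam}
i\partial_{\tau}c^{\pm}=\pm T_{V(c)}c^{\pm}.
\end{equation}
\begin{lemma}\label{global}
Every beam is the initial value of a global smooth solution of (\ref{beam}).
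The norms $\|c^{\pm}\|$ and the energy $\sum(n+2)|c_n|^2$ are conserved.
\end{lemma}
\begin{proof*}
The norms are conserved because $T_V$ is symmetric, and the derivative of the
energy is $\im\sum_l lV_l\bar q_l=0$. Put
$\|c\|_{(k)}^2:=\sum(n+2)^{2k}|c_n|^2$. For $m>n$ we have
$\kappa(m,n)\le(n+2)/(m+2)$, so for $k\ge1$
\[
\sum_{l>0}l^{k-1}|q_l|\le\sum_n(n+2)|c_n|\sum_{m>n}(m+2)^{k-2}|c_m|
\le C\|c\|_{(1/2)}\|c\|_{(k)}.
\]
Moreover $|q_l|\le|l|^{-1/2}\|c\|_{(1/2)}^2$. It follows that
\[
\|T_{V(c)}c^{\pm}\|_{(k)}
\le C\sum_l|V_l|\left(\|c\|_{(k)}+|l|^k\|c\|_{(0)}\right)
\le C\|c\|_{(1/2)}^2\|c\|_{(k)}.
\]
Thus (\ref{beam}) is a polynomial differential equation in each of these
Hilbert spaces, and energy conservation and Gr\"onwall's lemma exclude
blow-up.
\end{proof*}

\begin{proposition}\label{resonant}
There is a real quadratic form $\alpha$ on beams, invariant under
$c^{\pm}\mapsto e^{\pm ir}c^{\pm}$, such that for every neutral beam
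$\mathcal{R}(x(c))=x(\dot c)$ with
$i\dot c^{\pm}=\pm(T_{V(c)}+\alpha(c))c^{\pm}$.
\end{proposition}
\begin{proof*}
First we express the field equations in the frame (\ref{frame}). Write
$\bA=\mathsf{v}\,dt+\mathsf{w}\vartheta+\mathsf{u}\beta
+\bar{\mathsf{u}}\bar\beta$ and $D_K=K+[\mathsf{v},\cdot\,]$,
$D_{\xi}=\xi+[\mathsf{w},\cdot\,]$, $D_Z=Z+[\mathsf{u},\cdot\,]$,
$D_{\bar Z}=\bar Z+[\bar{\mathsf{u}},\cdot\,]$. The curvature is
\[
S\,dt\wedge\vartheta+iM\beta\wedge\bar\beta
+(X\,dt+Y\vartheta)\wedge\beta+(\bar X\,dt+\bar Y\vartheta)\wedge\bar\beta,
\]
where
\begin{align*}
S&=K\mathsf{w}-\xi\mathsf{v}+[\mathsf{v},\mathsf{w}],&
iM&=i\mathsf{w}+Z\bar{\mathsf{u}}-\bar Z\mathsf{u}
+[\mathsf{u},\bar{\mathsf{u}}],\\
X&=K\mathsf{u}-Z\mathsf{v}+[\mathsf{v},\mathsf{u}],&
Y&=(\xi+2i)\mathsf{u}-Z\mathsf{w}+[\mathsf{w},\mathsf{u}].
\end{align*}
The non-zero inner products of the coframe are $\langle dt,dt\rangle=-1$,
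$\langle dt,\vartheta\rangle=1$ and $\langle\beta,\bar\beta\rangle=2$, so the
Lagrangian is
$\frac12S\cdot S-2M\cdot M+2X\cdot\bar X-2(X\cdot\bar Y+Y\cdot\bar X)$.
Varying $\mathsf{w}$, $\bar{\mathsf{u}}$ and $\mathsf{v}$ gives, in this
order,
\begin{align}
D_KS+4M+2(D_{\bar Z}X+D_Z\bar X)&=0,\label{eqw}\\
D_K(Y-X)+(D_{\xi}+2i)X-2iD_ZM&=0,\label{equ}\\
D_{\xi}(S+2iM)+2(D_{\bar Z}X+D_Z\bar X)&=4D_Z\bar Y.\label{eqv}
\end{align}
In the last equation we used the Bianchi identity
$D_{\bar Z}Y=D_Z\bar Y-iD_{\xi}M$.

Consider the solutions (\ref{expansion}) for $x=x(c)$. Their charge is
$O(\eps^3)$ by neutrality, so by lemma \ref{constraint} all three equations
hold through the order $\eps^2$. Equation (\ref{equ}) is a component of $J$,
because $\beta$ is a spatial form, so it also holds at the order $\eps^3$. The
flow of $K$ commutes with $\mathcal{N}$, $\mathcal{G}$ and
$\langle\cdot\rangle$, so $x_1,x_2,x_3,x_*$ are $K$-invariant. Through the
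order $\eps^3$ the function $A_0$ only involves $x_1$ and $x_2$. Applying
lemma \ref{invariant} to $x_*$ we find, modulo $O(\eps^4)$,
\[
\mathsf{u}=\eps u+\eps^2u'+\eps^3(u''+t\dot u),\qquad
\mathsf{v}=\eps^2v+\eps^3v',\qquad \mathsf{w}=\eps^2w+\eps^3w',
\]
where all coefficients are functions of $z$ and $\dot u$ is the holomorphic
function which describes $x_*$. Put $f:=-i(\xi+2i)u$ and
$\dot f:=-i(\xi+2i)\dot u$, so that $f=\sum f_nz_1^n$ with
$f_n=d_n(c_n^+e_++c_n^-e_-)$. We indicate the order in $\eps$ of a curvature
component by a subscript. Then $S_1=M_1=X_1=0$, $Y_1=if$, $S_2=-\xi v$ and
$X_2=-Zv$.

At second order (\ref{eqw}) reads $2M_2=(Z\bar Z+\bar ZZ)v$, whence
\begin{equation}\label{combination}
\xi v+2iM_2=2iZ\bar Zv.
\end{equation}
Because $(\xi+2i)Z=Z\xi$, equation (\ref{equ}) now becomes $Z^2\bar Zv=0$. So
$v$ has no components in $\mathcal{H}_{m,n}$ with $m,n\ge1$, i.e.
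$v=v_0+\sum_{l\ge1}(v_l+\bar v_l)$ with $v_0$ constant and $v_l$ holomorphic
of degree $l$. We have $\xi v_l=ilv_l$ and $\bar ZZv_l=-lv_l$. The holomorphic
part of (\ref{eqv}) is therefore
\[
\sum_l2l(l+1)v_l=4\Pi_{\mathrm{h}}\left(Z\bar Y_2+[u,\bar Y_1]\right)
=-4i\,\Pi_{\mathrm{h}}[u,\bar f].
\]
Using (\ref{Szego}) and (\ref{su2}) we obtain
\begin{equation}\label{potential}
v_l=-\frac{2i}{l}\sum_n\frac{[f_{n+l},\bar f_n]}{d_{n+l}^2}\,z_1^l
=V_l\,z_1^l\,e_3.
\end{equation}
The constant $v_0$ is quadratic in $c$ and equivariant under the gauge
rotations about $e_3$, which act by $c^{\pm}\mapsto e^{\pm ir}c^{\pm}$. For
$r=\pi$ this is $c\mapsto-c$, which leaves $v_0$ unchanged. Hence
$v_0=\alpha(c)e_3$ with $\alpha$ as stated.

At third order $X_3=\dot u-Zv'+[v,u]$ and $KY_3=i\dot f$, so (\ref{equ})
becomes
\[
2i\dot f+2i[v,f]+[\xi v+2iM_2,u]=Z(\xi v'+2iM_3).
\]
By (\ref{combination}) we have $\xi v+2iM_2=-2i\sum_ll\bar v_l$, and applying
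$\Pi_{\mathrm{h}}$ yields
\[
\dot f=-\Pi_{\mathrm{h}}\Big([v,f]-\sum_ll[\bar v_l,u]\Big).
\]
By (\ref{Szego}) the term containing $\bar v_l$ and $f_n$, $n\ge l$, acquires
the factor
$\left(1-\frac{l}{n+2}\right)\frac{n-l+1}{n+1}=d_{n-l}^2/d_n^2$. With
(\ref{potential}) we find that $\dot f=\sum\dot f_mz_1^m$, where
\[
\dot f_m=-\Big[e_3,\ \alpha f_m+\sum_{l=1}^mV_lf_{m-l}
+\sum_{l\ge1}V_{-l}\frac{d_m^2}{d_{m+l}^2}f_{m+l}\Big].
\]
Dividing by $d_m$ and using (\ref{su2}) gives the result.
\end{proof*}
Consequently a neutral solution of (\ref{beam}) becomes a solution of
$\partial_{\tau}y=\mathcal{R}(y)$ with $Q=0$ once we multiply $c^{\pm}$ by the
phases $\exp(\mp i\int\alpha(c)d\tau)$. This does not change $|c_n|$.

\section{Beams of high frequency}\label{highsection}

If $c^{\pm}=e^{i\lambda\theta}a_{\pm}$ with $\lambda$ large, then $\kappa$ is
close to $1$ and $T_V$ is close to multiplication by $V$. This suggests that
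the densities $|c^{\pm}|^2$ stay fixed, while the local frequencies change at
the rate $\mp V'=\pm2\tilde q$. Here $\tilde q$ is the conjugate function,
$\tilde q_l=-i\sgn(l)q_l$. We need this picture for times $\tau$ of order
$\lambda$, on which a direct application of Gr\"onwall's lemma would lose a
factor $e^{C\lambda}$. The following proposition justifies it.

\begin{proposition}\label{limit}
Let $a_{\pm}$ be smooth real functions on the circle with
$\|a_+\|=\|a_-\|>0$ and let $\tilde q$ be the conjugate function of
$a_+^2-a_-^2$. Suppose that
\[
p_{\pm}(\sigma,\theta):=1\pm2\sigma\tilde q(\theta)>0\quad\mbox{on}\quad
[0,\sigma_0]\times\supp a_{\pm}.
\]
Then for all large integers $\lambda$ there is a neutral solution of
(\ref{beam}) with $c_n^{\pm}(0)=0$ for $|n-\lambda|>\sqrt{\lambda}$, such that
for all $\sigma\in[0,\sigma_0]$ and all bounded continuous functions $\Gamma$
\begin{equation}\label{distribution}
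\lim_{\lambda\to\infty}\sum_n\Gamma(n/\lambda)\,|c_n^{\pm}(\lambda\sigma)|^2
=\int\Gamma(p_{\pm}(\sigma,\theta))\,a_{\pm}(\theta)^2\,\frac{d\theta}{2\pi}.
\end{equation}
\end{proposition}
\begin{proof*}
Let $D_{\theta}:=-i\partial_{\theta}$ and let $\dd$ and $\dd^{-1}$ be the
Fourier multipliers which equal $d_n$ and $d_n^{-1}$ for $n\ge0$ and vanish
for $n<0$. If subscripts $>$ and $<$ denote the parts of positive and negative
frequency, then
\begin{equation}\label{product}
T_Ub=\dd^{-1}(U_>\,\dd b)+\dd(U_<\,\dd^{-1}b),\qquad
q(c)_>=\sum_{\pm}\pm\left(\dd^{-1}c^{\pm}\cdot\overline{\dd c^{\pm}}\right)_>.
\end{equation}
Fix $\mu,\nu>0$ such that $3\mu<p_{\pm}<\nu$ on
$[0,\sigma_0]\times\supp a_{\pm}$. All constants below are independent of
$\lambda$.

\emph{Step 1: an approximate solution.} Consider $e^{i\lambda\varphi}w$, where
$w$ and the real function $\varphi-\theta$ are smooth and periodic and
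$3\mu<\varphi'<\nu$ on $\supp w$. By non-stationary phase its Fourier
coefficients outside $I:=[3\mu\lambda,\nu\lambda]$ are
$O((\lambda+|n|)^{-\infty})$. On the amplitude $w$ the operator $D_{\theta}$
acts as $\lambda\varphi'+D_{\theta}$, which is inverted asymptotically by a
Neumann series, and $d_n=n+\frac32+O(n^{-1})$ has a full expansion in powers
of $n$. Hence $\dd^{\pm1}$ acts on $w$, up to $O(\lambda^{-\infty})$ in
$C^{\infty}$, by an asymptotic series of differential operators with leading
term $(\lambda\varphi')^{\pm1}$. For smooth $U$ the leading terms of
$[\dd,U]$ and $[\dd^{-1},U]$ are $D_{\theta}U$ and
$-(\lambda\varphi')^{-2}D_{\theta}U$. By (\ref{product}) the operator $T_U$
then acts by a series of differential operators which begins with
$U-(\lambda\varphi')^{-1}|D_{\theta}|U$.

We insert $e^{i\lambda\varphi_{\pm}}w_{\pm}$ into (\ref{beam}), put
$\tau=\lambda\sigma$ and let the phases absorb the whole potential, as in
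\cite{Grenier}. It then suffices to solve
\begin{gather*}
\partial_{\sigma}\varphi_{\pm}=\mp V,\qquad
i\partial_{\sigma}w_{\pm}=\Omega_{\pm}w_{\pm}+\lambda^{-1}(\ldots),\qquad
\Omega_{\pm}:=\mp\frac{|D_{\theta}|V}{\varphi'_{\pm}},\\
V=2|D_{\theta}|^{-1}\left(|w_+|^2-|w_-|^2\right)+\lambda^{-1}(\ldots)
\end{gather*}
in formal power series in $\lambda^{-1}$, with $\varphi_{\pm}=\theta$ and
$w_{\pm}=a_{\pm}$ at $\sigma=0$. Here $|D_{\theta}|^{-1}$ annihilates
constants, $V$ and $\Omega_{\pm}$ are real, and the omitted terms in the
equation for $w_{\pm}$ are supported in $\supp w_{\pm}$. We label the
coefficient of $\lambda^{-j}$ by a superscript $j$. At order zero
$|w^0_{\pm}|$ is constant in $\sigma$. This determines $V^0$, then
$\varphi^0_{\pm}$ with $(\varphi^0_{\pm})'=p_{\pm}$, and then $w^0_{\pm}$. At
order $j\ge1$ we have, for either sign,
\[
i\partial_{\sigma}w^j=\Omega^0w^j+\Omega^jw^0+G^j,
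\]
where $G^j$ is known from the lower orders. For any real $\Omega^j$ this
equation implies
$\partial_{\sigma}\re(\overline{w^0}w^j)=\im(\overline{w^0}G^j)$. We can
therefore determine in turn $\re(\overline{w^0}w^j)$, $V^j$, $\varphi^j$,
$\Omega^j$ and $w^j$. All of these are smooth for $\sigma\in[0,\sigma_0]$ and
$\supp w^j_{\pm}\subset\supp a_{\pm}$.

Truncate the series at a high order and discard the Fourier coefficients
outside $I$. This gives beams $b(\tau)$, $0\le\tau\le\lambda\sigma_0$, with
frequencies in $I$, such that $\|b^{\pm}\|_{L^{\infty}}\le C$, $U:=V(b)$ is
bounded in every $C^k$, $b^{\pm}(0)=e^{i\lambda\theta}a_{\pm}
+O(\lambda^{-\infty})$ and
\[
\rho^{\pm}:=i\partial_{\tau}b^{\pm}\mp T_Ub^{\pm}=O(\lambda^{-5})
\quad\mbox{in }L^2.
\]
Formula (\ref{distribution}) holds for $b$. For polynomial $\Gamma$ this
follows by differentiating $e^{i\lambda\varphi}w$, and the general case
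follows by uniform approximation on $[3\mu,\nu]$.

\emph{Step 2: bilinear estimates.} Let $b$ stand for $b^+$ or $b^-$. Suppose
that $|\partial_n^jm(l,n)|\le N\lambda^{-j}$ for $j\le2$ and real
$n\in[2\mu\lambda,(\nu+\mu)\lambda]$. After multiplying by a cut-off function
we can write $m(l,n)=\int\hat m(l,r)e^{irn/\lambda}dr$ for $n\in I$, with
$|\hat m(l,r)|\le CN/(1+r^2)$. For any function $\psi$ we then have
\begin{equation}\label{bilinear}
\Big\|\sum_{l,n}m(l,n)\psi_lb_ne^{i(l+n)\theta}\Big\|
=\Big\|\int\big(\hat m(D_{\theta},r)\psi\big)\,b(\cdot+r/\lambda)\,dr\Big\|
\le CN\|\psi\|.
\end{equation}
The same representation shows that
$\|\dd^{\pm1}b\|_{L^{\infty}}\le C\lambda^{\pm1}$. In (\ref{product}) the
outer factor $\dd^{-1}$ only meets frequencies $\ge3\mu\lambda$ and the outer
factor $\dd$ only frequencies $\le\nu\lambda$, so
\begin{equation}\label{Tbound}
\|T_Wb\|\le C\|W\|
\end{equation}
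for all $W$ of mean zero. If $\psi$ has mean zero and frequencies
$|l|\le\mu\lambda$, we claim that
\begin{equation}\label{commutators}
\begin{gathered}
\|(T_{\psi}-\psi)b\|\le C\lambda^{-1}\|\psi'\|,\qquad
\|[\dd^{\pm1},\psi]b\|\le C\lambda^{\pm1-1}\|\psi'\|,\\
\|[T_U,\psi]b\|\le C\lambda^{-2}\|\psi'\|.
\end{gathered}
\end{equation}
Indeed, put $\kappa_l(n):=\kappa(n+l,n)=(d_n/d_{n+l})^{\sgn l}$. The first two
estimates are (\ref{bilinear}), applied to $\psi'$, with
$m=(\kappa_l(n)-1)/l$ and $m=(d^{\pm1}_{n+l}-d^{\pm1}_n)/l$. For the third we
write $[T_U,\psi]=\sum_kU_ke^{ik\theta}[\kappa_k(D_{\theta}),\psi]$. When
$|k|\le\mu\lambda/2$ we take $m=(\kappa_k(n+l)-\kappa_k(n))/l$, for which
$N=C|k|\lambda^{-2}$. The remaining terms add up to
$O(\lambda^{-\infty})\|\psi\|_{L^{\infty}}$, because $U$ is uniformly smooth.

\emph{Step 3: stability.} We obtain $c(0)$ from $e^{i\lambda\theta}a_{\pm}$ by
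discarding the frequencies with $|n-\lambda|>\sqrt{\lambda}$ and multiplying
$c^-$ by a factor $1+O(\lambda^{-\infty})$ which restores neutrality. Let
$c(\tau)$ be the solution of lemma \ref{global} and split
$W:=V(c)-U=W^{\flat}+W^{\sharp}$, where $W^{\flat}$ contains the frequencies
$|l|\le\mu\lambda$. The main part of the error is a phase, which we separate
by writing
\[
\psi:=\int_0^{\tau}W^{\flat}d\tau',\qquad y^{\pm}:=\mp i\psi b^{\pm},\qquad
c=b+y+r,\qquad \mathcal{E}:=\|r^+\|+\|r^-\|+\lambda^{-1}\|\psi'\|.
\]
Then $\mathcal{E}(0)=O(\lambda^{-\infty})$ and
$\|y^{\pm}\|+\|r^{\pm}\|\le C\lambda\mathcal{E}$. We work on an interval
starting at $0$ on which $\mathcal{E}\le\lambda^{-3}$.

Consider $q(c)-q(b)$ modulo constants. The part which is linear in $r$ has
norm at most $C\mathcal{E}$, by (\ref{duality}) and (\ref{Tbound}). In the
part which is linear in $y$ the leading terms cancel, because $\psi$ is real:
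\[
\dd^{-1}y\cdot\overline{\dd b}+\dd^{-1}b\cdot\overline{\dd y}
=\mp i\,[\dd^{-1},\psi]b\cdot\overline{\dd b}
\pm i\,\dd^{-1}b\cdot\overline{[\dd,\psi]b}.
\]
By (\ref{product}) and (\ref{commutators}) this part also has norm at most
$C\mathcal{E}$. Each Fourier coefficient of the part which is quadratic in
$y+r$ is at most $C\lambda^2\mathcal{E}^2$. From the definition of $V$ we
conclude that
\begin{equation}\label{Wbound}
\|(W^{\flat})'\|+\lambda\|W^{\sharp}\|
\le C\left(\mathcal{E}+\lambda^{5/2}\mathcal{E}^2\right)\le C\mathcal{E}.
\end{equation}

A direct computation gives, for either sign,
\[
i\partial_{\tau}r=\pm\left(T_{V(c)}r+T_{W^{\sharp}}b
+(T_{W^{\flat}}-W^{\flat})b+T_Wy\right)-i[T_U,\psi]b-(1\mp i\psi)\rho.
\]
The first term does not change $\|r\|$, because $T_{V(c)}$ is symmetric. The
three terms containing $b$ explicitly are $O(\lambda^{-1}\mathcal{E})$ by
(\ref{Tbound}), (\ref{commutators}) and (\ref{Wbound}). As $y$ has
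$O(\lambda)$ non-zero Fourier coefficients,
\[
\|T_Wy\|\le\|W\|\sum_n|y_n|\le C\lambda^{3/2}\mathcal{E}^2
\le C\lambda^{-1}\mathcal{E}.
\]
The last term is $O(\lambda^{-5})$, and
$\|\partial_{\tau}\psi'\|\le C\mathcal{E}$ by (\ref{Wbound}). Altogether
\[
\mathcal{E}(\tau)\le\mathcal{E}(0)
+C\int_0^{\tau}\left(\lambda^{-1}\mathcal{E}+\lambda^{-5}\right)d\tau'.
\]
Since $\tau\le\lambda\sigma_0$, Gr\"onwall's lemma gives
$\mathcal{E}\le C\lambda^{-4}$. For large $\lambda$ this improves on our
assumption, so by continuity it holds on all of $[0,\lambda\sigma_0]$. Hence
$\|c^{\pm}-b^{\pm}\|=O(\lambda^{-3})$ and (\ref{distribution}) carries over
from $b$ to $c$.
\end{proof*}

The growth of the frequency is limited by the condition $p_{\pm}>0$, which
says that no part of the beam may run out of energy. We therefore look for a
profile in which nearly all of the beam loses energy at the same rate, whereas
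a tiny remainder gains it very fast. A conformal map provides one.
\begin{lemma}\label{profile}
Let $0<\eta<1$, $R>1$ and $\sigma_0:=(1-\eta)/2$. There are functions
$a_{\pm}$ which satisfy the assumptions of proposition \ref{limit} and
\[
\sum_{\pm}\int\min\big(p_{\pm}(\sigma_0,\theta),R\big)\,a_{\pm}^2\,d\theta
<2\eta\sum_{\pm}\int a_{\pm}^2\,d\theta.
\]
\end{lemma}
\begin{proof*}
The set
\[
\mathcal{D}:=\{x+iy\mid x>0,\ y>-1\}\cup\{x+iy\mid x<0,\ y<1\}
\cup\{iy\mid |y|<1\}
\]
is open and star-shaped. Let $\phi$ be a Riemann map of the unit disc onto
$\mathcal{D}$ with $\phi(0)=0$. We have
$\im\phi^2\ge-2|\phi|\ge-\frac14|\phi|^2-4$, so
$\im(\phi^2+6i)>-\frac14|\phi^2+6i|$. Thus $\phi^2+6i$ takes values in a
sector of opening less than $3\pi/2$. A holomorphic function on the disc with
values in a sector of opening $\pi/p_0$ lies in the Hardy space of every
exponent $p<p_0$ (apply \cite{Duren} theorem 3.2 to a suitable power). So
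$\phi$ lies in the Hardy space of exponent $4/3$. In particular
$\phi(re^{i\theta})$ converges almost everywhere and in $L^1$, as $r\to1$, to
a function $\phi^*$ with values in $\partial\mathcal{D}$. Its real part is not
zero, because $\phi$ is not constant.

The function $\Psi(x+iy):=|x|\min(1+(1-\eta)\sgn(x)y,R)$ is continuous on
$\overline{\mathcal{D}}$, where $0\le\Psi\le R|x|$. On $\partial\mathcal{D}$
either $x=0$ or $\sgn(x)y=-1$, so $\Psi=\eta|x|$ there. By Vitali's theorem
$\int\Psi(\phi(re^{i\theta}))d\theta\to\eta\int|\re\phi^*|d\theta$. We can
therefore fix $r<1$ such that $q+i\tilde q:=\phi(re^{i\theta})$ satisfies
\begin{equation}\label{efficient}
\int\Psi(q+i\tilde q)\,d\theta<2\eta\int|q|\,d\theta.
\end{equation}
Note that $q$ is smooth, has mean zero and has $\tilde q$ as its conjugate
function.

Choose smooth real functions $\chi_{\pm}$ on $\mathbb{R}$ with
$\chi_+^2-\chi_-^2=x$ and $\chi_{\pm}=0$ for $\pm x\le-1$. (Choose $\chi_+$
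for $x\le0$, equal to $1$ near $0$, and solve for $\chi_-$. Then continue
$\chi_-$ to $x>0$ and solve for $\chi_+$.) For $\delta>0$ put
$a_{\pm}:=\sqrt{\delta}\,\chi_{\pm}(q/\delta)$, so that $a_+^2-a_-^2=q$. The
curve $q+i\tilde q$ is a compact subset of $\mathcal{D}$, so for small
$\delta$ we have $\pm\tilde q>-1$ on $\supp a_{\pm}$. Hence $p_{\pm}>\eta$
there for all $\sigma\le\sigma_0$. As $\delta\to0$ the functions $a_{\pm}^2$
converge uniformly to $\max(\pm q,0)$, and the desired inequality follows from
(\ref{efficient}).
\end{proof*}

\section{Weak turbulence on the Einstein cylinder}\label{mainsection}

We can now return to the Yang-Mills equations and to a general $\g$. Our first
result says that a field of arbitrarily small amplitude can transfer
practically all of its energy to much higher frequencies.
\begin{theorem}\label{cascade}
Suppose that $\g$ is not abelian and let $0<\eta<1$ and $R>1$. For every
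sufficiently large integer $\lambda$ there is a family of Yang-Mills fields
$\bA^{\eps}$ on intervals $[0,t_{\eps}]$, defined for small $\eps>0$, with
$t_{\eps}\in2\pi\mathbb{N}$ and $t_{\eps}\le\lambda\eps^{-2}$, such that:
\begin{enumerate}
\item $A$ and $E$ are $O(\eps)$ in every $H^k$, uniformly on $[0,t_{\eps}]$,
\item $\mu_0\big((\lambda-\eta\lambda,\lambda+\eta\lambda)\big)>1-\eta$ and
$\mu_{t_{\eps}}\big((R\lambda,\infty)\big)>1-\eta$,
\item for all $s>1$,
$\displaystyle\lim_{\eps\to0}
\frac{\|F(t_{\eps})\|_{H^{s-1}}}{\|F(0)\|_{H^{s-1}}}
\ge\sqrt{1-\eta}\,\Big(\frac{R}{2}\Big)^{s-1}$.
\end{enumerate}
\end{theorem}
\begin{proof*}
Take $a_{\pm}$ and $\sigma_0$ from lemma \ref{profile}, with $\eta/3$ in place
of $\eta$, and let $c$ be the solution of proposition \ref{limit}. Put
$m:=\|a_+\|^2+\|a_-\|^2$. The conserved energy $\sum(n+2)|c_n|^2$ equals
$\lambda m(1+o(1))$ as $\lambda\to\infty$. At $\tau_0:=\lambda\sigma_0$ we
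have
\[
\sum_{n+2\le R\lambda}(n+2)|c_n|^2
\le\lambda\sum_n\min(n/\lambda,R)|c_n|^2+2\sum_n|c_n|^2
\le\lambda m\left(\tfrac23\eta+o(1)\right).
\]
Fix $\lambda$ so large that the initial frequencies $n+2$ all lie in
$(\lambda-\eta\lambda,\lambda+\eta\lambda)$ and that at $\tau_0$ more than the
fraction $1-\eta$ of the energy lies above $R\lambda$.

Proposition \ref{resonant} and corollary \ref{averaging} now give Yang-Mills
fields with the first property. Moreover, $\eps^{-1}F(0)$ and
$\eps^{-1}F(t_{\eps})$ converge in every $H^k$ to the fields of linear
solutions whose energies at frequency $n+2$ are proportional to
$(n+2)|c_n(0)|^2$ and $(n+2)|c_n(\tau_0)|^2$. This implies the third property.
At both times $\Delta_A\to\Delta_0$ in the norm resolvent sense, so $\mu_0$
and $\mu_{t_{\eps}}$ converge weakly to the energy spectra of these linear
solutions. The second property follows, because the intervals in it are open.
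\end{proof*}

The Sobolev norms of these fields grow by a large factor, but they remain of
order $\eps$. To magnify them we use the conformal invariance of the
Yang-Mills equations in four dimensions. The point is that a conformal
transformation can contract the initial and the final Cauchy surface in
exactly the same way, however far apart they are.
\begin{proposition}\label{conformal}
For each $s>1$ there are $k\in\mathbb{N}$ and $C>0$ with the following
property. Let $\bA$ be a Yang-Mills field on $[0,t_*]$,
$t_*\in2\pi\mathbb{N}$, with $\|A\|_{C^k}\le1$ at $t=0$ and $t=t_*$. Then for
every $\gamma\ge1$ there is a Yang-Mills field $\bA_{\gamma}$ on $[0,t_*]$
such that
\begin{align*}
\|\bA_{\gamma}(0)\|_s&\le C\gamma^{s-1/2}\|F(0)\|_{H^{s-1}},\\
\|\bA_{\gamma}(t_*)\|_s&\ge\gamma^{s-1/2}
\left(C^{-1}\|F(t_*)\|_{H^{s-1}}-C\|F(t_*)\|_{L^2}\right).
\end{align*}
\end{proposition}
\begin{proof*}
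Fix a smooth function $\chi$ on $\mathbb{R}$ with $\chi(y)+\chi(-y)=1$ and
$\chi(y)=0$ for $y\ge\frac12$. For at least one of the two functions
$y=\pm\re\zeta_1$ on $S^3$ we have
\begin{equation}\label{half}
\|\chi(y)F(t_*)\|_{H^{s-1}}\ge\tfrac12\|F(t_*)\|_{H^{s-1}}.
\end{equation}
As the Hessian of $y$ is $-yh$, the Lie derivative of $g$ along
$y\sin t\,\partial_t-\cos t\,\nabla y$ is $2y\cos t\;g$. This conformal
Killing field is tangent to the slices $t\in2\pi\mathbb{Z}$, so its flow
$\Theta$ with parameter $\log\gamma$ maps $[0,t_*]\times S^3$ onto itself.
Integrating the flow on the two boundary slices we find that
$\Theta^*g=(\gamma w)^{-2}g$ there, with
\[
w:=\tfrac12(1-y)+\tfrac12\gamma^{-2}(1+y).
\]
Note that $0<w\le1$ and that all derivatives of $w$ are bounded uniformly in
$\gamma$.

Let $\bA_{\gamma}:=\Theta_*\bA$. Its norms are those of $\bA$ computed with
the metric $\Theta^*g$, for which the electric and magnetic fields on the
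boundary slices are $\gamma wF$. Let $\Delta$ and $\|\cdot\|_w$ be the
connection Laplacian of $A$ and the $L^2$-norm on one-forms for the metric
$w^{-2}h$. Extracting the constant factors $\gamma$ gives
\begin{equation}\label{scaling}
\|\bA_{\gamma}(t)\|_s=\gamma^{s-1/2}
\big\|(2\gamma^{-2}+\Delta)^{(s-1)/2}\,wF(t)\big\|_w,\qquad t=0,t_*.
\end{equation}

Take an even integer $k\ge s-1$. We claim that for $0\le r\le k$ and all
one-forms $G$
\begin{equation}\label{sandwich}
C^{-1}\|\chi(y)G\|_{H^r}\le\|(1+\Delta)^{r/2}wG\|_w\le C\|G\|_{H^r},
\end{equation}
uniformly in $\gamma$ and $A$. For $r=0$ this follows from
$\|wG\|_w^2=\int w|G|^2$, where the integral is taken with respect to $h$. The
Levi-Civita connections of $w^{-2}h$ and $h$ differ by terms linear in $dw/w$,
and $\Delta$ carries an overall factor $w^2$. Hence $w^{-1}\Delta w$ is a
second order operator whose coefficients are polynomials in $w$, $A$ and their
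derivatives. This proves the upper bound for $r=k$. The lower bound for $r=k$
is the interior elliptic estimate on the set $\{y<\frac34\}$, where
$w\ge\frac18$. The remaining cases follow by interpolation of the linear maps
$G\mapsto wG$ and $G\mapsto\chi(y)w^{-1}G$.

Finally, for $x\ge0$ and $r=s-1$ we have
\[
C^{-1}(2\gamma^{-2}+x)^{r/2}\le(1+x)^{r/2}
\le C\big(1+(2\gamma^{-2}+x)^{r/2}\big).
\]
Combining this with (\ref{half}), (\ref{scaling}) and (\ref{sandwich}) gives
both estimates.
\end{proof*}

\begin{theorem}\label{instability}
Suppose that $\g$ is not abelian and let $s>1$. For all $\delta>0$ and $N>0$
there are a time $t_*>0$ and a Yang-Mills field $\bA$ on $[0,t_*]\times S^3$
such that
\[
\|\bA(0)\|_s\le\delta\qquad\mbox{and}\qquad\|\bA(t_*)\|_s\ge N.
\]
\end{theorem}
\begin{proof*}
Let $k$ and $C$ be as in proposition \ref{conformal}. Choose $R$ so large that
$\Gamma:=\frac12(R/2)^{s-1}$ satisfies
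$\delta C^{-1}(C^{-1}\Gamma-C)\ge N$ and apply theorem \ref{cascade} with
$\eta=\frac12$. For small $\eps$ the field $\bA^{\eps}$ satisfies
$\|A\|_{C^k}\le1$, and with $t_*:=t_{\eps}$ and $n_0:=\|F(0)\|_{H^{s-1}}$ we
have
\[
0<Cn_0\le\delta,\qquad\|F(t_*)\|_{H^{s-1}}\ge\Gamma n_0,\qquad
\|F(t_*)\|_{L^2}=\|F(0)\|_{L^2}\le n_0.
\]
Define $\gamma\ge1$ by $C\gamma^{s-1/2}n_0=\delta$. By proposition
\ref{conformal} the field $\bA^{\eps}_{\gamma}$ has both properties.
\end{proof*}

Call the vacuum \emph{stable of order $s$} if
$\sup_{t\ge0}\|\bA(t)\|_s$ tends to zero with $\|\bA(0)\|_s$, uniformly over
all Yang-Mills fields. Theorem \ref{instability} completely determines when
this happens.
\begin{corollary}
The Yang-Mills vacuum on the Einstein cylinder is stable of order $s\ge1$ if
and only if $s=1$ or $\g$ is abelian.
\end{corollary}
\begin{proof*}
For $s=1$ the norm is conserved. If $\g$ is abelian, then
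$\Lambda_A=\Lambda_0$ commutes with Maxwell's equations, so all the norms are
conserved. In the remaining cases theorem \ref{instability} applies.
\end{proof*}

\section{Conclusions}\label{conclusions}

Small Yang-Mills fields on the Einstein cylinder are weakly turbulent in the
sense of \cite{Colliander+}, in every Sobolev norm that is stronger than the
energy. The transfer can be almost complete, and for a fixed profile it takes
place on the time scale $\eps^{-2}$, which by lemma \ref{return} is the first
one on which the interaction has a leading order effect. The mechanism is the
Coulomb force between the colour charges carried by the field itself.

Our results have three limitations. We obtain arbitrarily large growth in
finite time, but not a single solution whose norm is unbounded as
$t\to\infty$. We have not estimated the time $t_*$ of theorem
\ref{instability} in terms of $\delta$ and $N$. Finally, the beams have a
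definite helicity, so they are neither spherically symmetric nor invariant
under reflection in the equator. Our theorems therefore do not decide the
corresponding questions for the spherically symmetric model of
\cite{Maliborski,Chatzikaleas+} or for anti-de Sitter spacetime with
reflecting boundary conditions.

\end{document}
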